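\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Optimal discrepancy by moving points, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far the star discrepancy of $n$ iid points in $\R^d$ can be reduced by moving $m$ of them. For all $\sqrt n\le m\le n$, the best bound valid for every distribution is of order $\ln^{\alpha}(em^2/n)/m$, where $\alpha=0$ on the line, $\alpha=1$ in the plane, and $\alpha=d-1/2$ for $d\ge3$.
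\end{abstract}

\maketitle

\section{Main results}

Let $X_1,\dots,X_n$ be independent points with a common distribution $\mu$ on $\R^d$, and let $\mu_n=\frac1n\sum_i\delta_{X_i}$. For a signed measure $\nu$, write $\|\nu\|=\sup_B|\nu(B)|$, where $B$ runs over the orthants $(-\infty,x_1]\times\dots\times(-\infty,x_d]$. The star discrepancy of the sample is
\[
D_n=D_n(X_1,\dots,X_n)=\|\mu_n-\mu\|,
\]
and VC theory gives $\E D_n=O(\sqrt{d/n})$. Smirnov and Vershynin \cite{SV1} proved that on the line, moving $O(m)$ points brings $D_n$ down to $O(1/m)$. They later obtained the bound $O_d(\ln^{3d/2+1}(2n)/m)$ in $\R^d$ \cite{SV2}. We find the exact order in every dimension and for every budget. Put
\[
\alpha_1=0,\qquad \alpha_2=1,\qquad \alpha_d=d-\tfrac12\quad\text{for } d\ge3.
\]

\begin{theorem}[Optimal trade-off]\label{main}
For every distribution $\mu$ on $\R^d$ and every $m\in[\sqrt n,n]$, one can replace at most $m$ sample points on average so that
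\begin{equation}\label{eq:main}
D_n\le C_d\,\frac{\ln^{\alpha_d}(em^2/n)}{m}.
\end{equation}
\end{theorem}

Here the replacement rule may depend on $\mu$, and \eqref{eq:main} holds for every realization of the sample. The number of replaced points exceeds $m+t\sqrt n$ with probability at most $e^{-2t^2}$.

The bound is optimal throughout its range.

\begin{proposition}[Lower bound]\label{lower}
For all $d$, $n$ and $m\in[\sqrt n,n]$, there is a distribution $\mu$ on $\R^d$ with the following property. With probability at least $1-e^{-2m^2/n}$, every sequence $\tilde X_1,\dots,\tilde X_n\in\R^d$ that differs from the sample in at most $m$ places satisfies
\[
D_n(\tilde X_1,\dots,\tilde X_n)\ge c_d\,\frac{\ln^{\alpha_d}(em^2/n)}{m},
\]
where $c_d>0$. For $d=2$, one can take the uniform distribution on the unit square.
\end{proposition}

By Markov's inequality, a rule that moves at most $m/2$ points on average obeys this lower bound with probability at least $1/3$. The case $m=\sqrt n$ shows that budgets below $\sqrt n$ cannot improve the order $n^{-1/2}$ of the untouched sample.

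For $d\ne2$, we deduce Theorem~\ref{main} from a statement about arbitrary set systems. It says that the loss over $1/m$ is at most the combinatorial discrepancy of $m^2/n$ points.

\begin{theorem}[From colorings to moves]\label{transfer}
Let $\cB$ be a countable family of Borel subsets of $\R^d$ that contains $\R^d$. Let $h:[1,\infty)\to[1,\infty)$ be nondecreasing, with $h(\lambda p)\le A\lambda^\beta h(p)$ for all $\lambda,p\ge1$, where $0\le\beta<1/2$. Assume that any $p$ points $x_1,\dots,x_p$ admit signs $\sigma_i=\pm1$ with
\[
\sup_{B\in\cB}\Bigl|\sum_{i=1}^p\sigma_i\one_B(x_i)\Bigr|\le h(p).
\]
Then for every $\mu$ and every $m\in[\sqrt n,n]$, one can replace at most $m$ sample points on average so that the new empirical measure $\tilde\mu_n$ always satisfies
\[
\sup_{B\in\cB}|\tilde\mu_n(B)-\mu(B)|\le C_{A,\beta}\,\frac{h(m^2/n)}{m}.
\]
\end{theorem}

For half-lines, alternating signs give $h=1$, and we recover the bound of \cite{SV1}. For orthants, Nikolov \cite{Nik} proved that $h(p)=C_d\ln^{d-1/2}(ep)$ is admissible. Since orthants with rational corners suffice, these two facts give Theorem~\ref{main} for $d=1$ and $d\ge3$. The plane needs a separate argument, which saves a further square root of the logarithm.

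Our lower bound for $d\ge3$ is of interest even when all points may be moved. In that case a single distribution serves for every $n$.

\begin{corollary}[A hardest distribution]\label{hard}
For $d\ge3$, there is a Borel set $E\subset[0,1]^d$ of positive volume such that, for every $n$, any $n$ points have star discrepancy at least $c_d\ln^{d-1/2}(en)/n$ with respect to the uniform distribution on $E$.
\end{corollary}

\begin{remark}[Moving all points]
Aistleitner, Bilyk and Nikolov \cite{ABN} showed that every distribution admits $n$ points with discrepancy $O_d(\ln^{d-1/2}(en)/n)$. They asked whether any measure is harder to approximate than Lebesgue measure, for which classical constructions give the exponent $d-1$. M.~Ullrich \cite{Ull} recently gave a positive answer for $d\ge3$. He combined a new upper bound for Lebesgue measure with measures, depending on $n$, that force discrepancy $(\ln n)^{d-1-o(1)}/n$. Corollary~\ref{hard} raises this exponent to $d-1/2$, so the bound of \cite{ABN} is sharp for $d\ge3$.
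\end{remark}

\begin{remark}[Why the plane is different]
The combinatorial discrepancy of orthants has order $\ln^{d-1/2}p$ for all $d\ge2$, by Nikolov's theorem and the recent lower bounds of Wei \cite{Wei}, Wengiel \cite{Wen} and Lei \cite{Lei}. These lower bounds do not apply directly to our problem, because a moved point may land outside the support of $\mu$. In the plane, moves really do better than colorings. For $d\ge3$, we construct measures for which low discrepancy itself forces almost all points into the support.
\end{remark}

\begin{remark}[Other work]
Removing points, rather than moving them, was studied on the line by Bilyk and Steinerberger \cite{BS}. For the uniform distribution on the cube, online thinning was introduced by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas \cite{DFGGR}. In that more restrictive model, Ezeunala, Jha and Jiang \cite{EJJ} reach discrepancy $O(\ln^{d+1}(n)/n)$ by discarding a fixed small fraction of the points. Lei \cite{Lei} treats two-sample thinning, also with a fixed fraction of deletions.
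\end{remark}

\begin{remark}[Scope]
In the plane we give an explicit near-linear time algorithm, which replaces a fixed number of points and succeeds with high probability; see Lemma~\ref{planar} and \S\,\ref{complexity}. We make no claim about running time in the other results. For $d\ge3$, the distribution in Proposition~\ref{lower} depends on $n$ and $m$, and we do not determine the trade-off for the uniform distribution on the cube. At $m=n$, that is the classical open problem on the order of the star discrepancy.
\end{remark}

Throughout the proofs,
\[
k=m^2/n\in[1,n],\qquad L=\ln(ek).
\]
The positive constants $c,C$ may change from line to line. They depend only on $d$, or in \S\,\ref{sec:transfer} only on $A$ and $\beta$. The concentration inequalities we use can be found in \cite{BLM}.

\section{Proof of Theorem \ref{transfer}}\label{sec:transfer}

We first allow fractions of points to be moved. This turns the problem into a linear program whose dual is controlled by an empirical process. The coloring hypothesis is used twice: to bound this process, and to round the fractional solution. In this section $\|\nu\|=\sup_{B\in\cB}|\nu(B)|$.

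Let us begin by checking that it is enough to succeed half of the time.

\begin{lemma}\label{half}
Let $S\subset(\R^d)^n$ be a Borel set, and let $\dist(X,S)$ be the least number of points of $X=(X_1,\dots,X_n)$ that must be replaced to obtain a sequence in $S$. If $m\ge\sqrt n$ and $\PP\{\dist(X,S)\le m/2\}\ge1/2$, then
\[
\E\dist(X,S)\le m\quad\text{and}\quad\PP\{\dist(X,S)>m+t\sqrt n\}\le e^{-2t^2}\quad(t\ge0).
\]
\end{lemma}

\begin{proof}
The variable $Y=(\dist(X,S)-m/2)_+$ changes by at most $1$ when one point changes, so $\Var Y\le n/4$ by the Efron--Stein inequality. Since $\PP\{Y>0\}\le1/2$, the Cauchy--Schwarz inequality gives $(\E Y)^2\le\frac12\E Y^2$, that is, $(\E Y)^2\le\Var Y$. Hence $\E Y\le\sqrt n/2\le m/2$. The tail bound is McDiarmid's inequality.
\end{proof}

We apply this to the set $S$ of sequences with the desired discrepancy, and replace the sample by a nearest element of $S$. (By the measurable selection theorem, the distance and the nearest element can be taken measurable for the completion of $\mu^{\otimes n}$.)

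The rounding step is the standard one of Lov\'asz, Spencer and Vesztergombi \cite{LSV}.

\begin{lemma}\label{round}
Let $x_i$ be finitely many points with weights $w_i\ge0$ such that $\sum w_i\le s$, where $s\ge1$. There are integers $\tilde w_i\in\{\lfloor w_i\rfloor,\lceil w_i\rceil\}$ with $\sum\tilde w_i\le\sum w_i$ and $\|\sum(\tilde w_i-w_i)\delta_{x_i}\|\le Ch(s)$.
\end{lemma}

\begin{proof}
Round the weights down to multiples of $2^{-J}$, with $J$ so large that the error is at most $1$. For $j=J,\dots,1$, consider the points whose current weight is an odd multiple of $2^{-j}$. There are at most $2^js$ of them. Take signs $\sigma_i$ from the hypothesis, reversed if necessary so that $\sum\sigma_i\le0$, and add $2^{-j}\sigma_i$ to these weights. All weights become multiples of $2^{1-j}$ and stay in $[\lfloor w_i\rfloor,\lceil w_i\rceil]$, and their sum does not grow. The error of this step is at most $2^{-j}h(2^js)\le A2^{-j/2}h(s)$. Sum over $j$.
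\end{proof}

We need two theorems of Rudelson and Vershynin. A class of functions $G$ \emph{$t$-shatters} a finite set $P$ if there is a function $b$ on $P$ such that, for each $P'\subset P$, some $g\in G$ satisfies $g\ge b+t$ on $P'$ and $g\le b$ on $P\setminus P'$. Let $v(G,t)$ be the largest size of a $t$-shattered set. Let $\Ent(G,t)$ be the logarithm of the largest size of a subset of $G$ that is $t$-separated in $L^2(\lambda)$ for some finitely supported probability measure $\lambda$. By \cite[Theorem~1.2]{RV}, every class satisfies
\begin{equation}\label{RV1}
\int_0^\infty\sqrt{\Ent(G,t)}\,dt\le C\int_0^\infty\sqrt{v(G,t)}\,dt.
\end{equation}
By \cite[Theorem~1.3]{RV}, if $v(G,2t)\le\frac12v(G,t)$ for all $t>0$, then
\begin{equation}\label{RV2}
\Ent(G,t)\le C\,v(G,ct)\quad\text{for all }t>0.
\end{equation}
The constants in both bounds are absolute. The second bound will be used in \S\,\ref{sec:lower}.

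Let $F$ be the convex hull of the functions $\pm\one_B$, $B\in\cB$, so that $\|\nu\|=\sup_{f\in F}\nu(f)$. For a constant $\theta\in(0,1]$ to be chosen later, set
\[
V=\frac{\theta k}{h(k)},\qquad\tau(s)=\min\{1,\max\{0,s\}\},\qquad G=\{\tau\circ f:\ f\in VF\}.
\]

\begin{lemma}\label{process}
For every sample size $N$, we have $\E\sup_{g\in G}|\mu_N(g)-\mu(g)|\le C\sqrt{\theta k/N}$, where $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Suppose that $G$ $t$-shatters $x_1,\dots,x_p$, where $p\ge1$. Then $t\le1$. Take signs $\sigma_i$ for these points from the hypothesis. Shattering provides $f,f'\in VF$ with $\sigma_i\bigl(\tau(f(x_i))-\tau(f'(x_i))\bigr)\ge t$ for all $i$. Since $\tau$ is nondecreasing and $1$-Lipschitz, the same inequalities hold without $\tau$. Adding them, we get
\[
pt\le2Vh(p)=2\theta k\,h(p)/h(k).
\]
If $p\le k$, this gives $p\le2\theta k/t$. If $p>k$, it gives $(p/k)^{1-\beta}\le2A\theta/t$. Since $A\ge1\ge\theta$, we conclude that
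\[
v(G,t)\le\theta k\,(2A/t)^{1/(1-\beta)}\quad\text{for }t\le1,
\]
while $v(G,t)=0$ for $t>1$. As $\beta<1/2$, the right side of \eqref{RV1} is at most $C\sqrt{\theta k}$. Since $0\in G$, symmetrization and Dudley's entropy bound finish the proof.
\end{proof}

Now we set up the linear program. Let $\mu'$ be the empirical measure of an independent sample $Y_1,\dots,Y_N$ from $\mu$. Choose $N\ge n$ so large that $\|\mu'-\mu\|\le1/n$ with probability at least $3/4$. Lemma~\ref{process} allows this, because $G$ contains the functions $\tau(V)\one_B$. For $s\in[0,1]^n$ and $u\in[0,\infty)^N$, let $\nu^-=\sum s_i\delta_{X_i}$ be the removed mass and $\nu^+=\sum u_j\delta_{Y_j}$ the inserted mass. Define
\[
\Phi=\min_{s,u}\Bigl\{\sum_{i=1}^n s_i+V\,\bigl\|n\mu_n-\nu^-+\nu^+-n\mu'\bigr\|\Bigr\}.
\]
All measures here live on a finite set, so this is a finite linear program. Write the second term as a maximum over $f\in VF$ and exchange the minimum and the maximum. Minimizing over $u$ forces $f(Y_j)\ge0$ for all $j$, and minimizing over $s$ gives
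\[
\Phi=\max\Bigl\{\sum_{i=1}^n\min\{1,f(X_i)\}-n\mu'(f):\ f\in VF,\ f(Y_j)\ge0\text{ for all }j\Bigr\}.
\]
We have $\min\{1,f\}\le\tau\circ f$ everywhere, and $f\ge\tau\circ f$ wherever $f\ge0$. Therefore
\[
\E\Phi\le n\,\E\sup_{g\in G}\bigl(\mu_n(g)-\mu'(g)\bigr)\le C\sqrt{\theta kn}=C\sqrt\theta\,m
\]
by Lemma~\ref{process}. Fix $\theta$ so that the right side is at most $m/8$.

With probability at least $1/2$, we then have both $\Phi\le m/2$ and $\|\mu'-\mu\|\le1/n$. On this event, the optimal $\nu^-$ has mass at most $m/2$, and
\[
\|n\mu_n-\nu^-+\nu^+-n\mu\|\le\Delta:=\frac m{2V}+1\le C\,\frac nm\,h(k).
\]
If $\Delta>n$, the desired bound holds without any moves. Otherwise $\nu^+$ has mass at most $m/2+\Delta\le2n$, because $\R^d\in\cB$. Apply Lemma~\ref{round} to $\nu^-$ and to $\nu^+$. This removes at most $m/2$ whole sample points and inserts some whole points, with an additional error of at most
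\[
Ch(2n)\le C\sqrt{n/k}\;h(k)=C\,\frac nm\,h(k).
\]
The numbers of removed and inserted points differ by at most the total error, again because $\R^d\in\cB$. We make them equal by discarding inserted points or inserting arbitrary ones, which at most doubles the error.

Thus, with probability at least $1/2$, at most $m/2$ moves give discrepancy at most $Ch(k)/m$. Lemma~\ref{half} completes the proof of Theorem~\ref{transfer}, and with it the proof of Theorem~\ref{main} for $d\ne2$.

\section{Proof of Theorem \ref{main} in the plane}\label{sec:plane}

Here we discard a fixed part of the sample and rebuild it in one upward sweep, adding points only where they are missing.

We may assume that $\mu$ lives on $(0,1)^2$ and has uniform marginals. Indeed, by Sklar's theorem every planar distribution is the image of such a measure under the coordinatewise quantile map. Preimages of orthants under this map are orthants, so applying it increases neither the discrepancy nor the number of moves.

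Fix an integer $1\le r\le n$, the number of points to be replaced. Let $T=n/r$, and let $\ell$ be the least positive integer with $2^\ell\ge r^2/n$. Then
\begin{equation}\label{scales}
r2^{-\ell}\le T,\qquad n2^{-\ell}\le T^2.
\end{equation}
We work with the grid of mesh $2^{-\ell}$ and with dyadic intervals that are open on the left. The \emph{excess} of a set $U$ is the current number of points in $U$ minus $n\mu(U)$. We denote it by $e(U)$, and abbreviate $e(J,t)=e(J\times(0,t])$.

\smallskip
Algorithm 1:
\begin{itemize}
\item Remove the last $r$ sample points.
\item For $t=2^{-\ell},2\cdot2^{-\ell},\dots,1$, repeat the following as long as $e((0,1],t)<0$. Starting from $J=(0,1]$, pass to a half $J'$ of $J$ with $e(J',t)<0$, and continue until the interval has length $2^{-\ell}$. Insert a point at the center of the resulting cell $J\times(t-2^{-\ell},t]$.
\item There are now at least $n$ points. Discard inserted points until $n$ remain.
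\end{itemize}
\smallskip

A suitable half always exists because the excess is additive. The rule of serving only those who are behind is in the spirit of the chairman assignment problem \cite{Tij}.

\begin{lemma}\label{planar}
For every $u\ge0$, the output of Algorithm~1 satisfies $D_n\le C(\ell+u)/r$ with probability at least $1-e^{-u}$.
\end{lemma}

\begin{proof}
Let $e$ denote the excess just before the last step. That step discards $e((0,1]^2)\le\|e\|$ points, so it suffices to show that $\|e\|\le CT(\ell+u)$ with the stated probability.

\emph{Step 1. Grid orthants.} For a dyadic interval $J$ of length at least $2^{-\ell}$ and a grid value $t$, let
\[
W(J,t)=\max_{s}\Bigl(\#\{i\le n-r:\ X_i\in J\times(s,t]\}-n\mu(J\times(s,t])\Bigr)\ge0,
\]
where $s$ runs over grid values in $[0,t]$. We claim that
\begin{equation}\label{onesided}
e(J,t)\le1+W(J,t).
\end{equation}
Let $s\le t$ be the last stage at which a point was inserted above $J$, or $s=0$ if there is none. Just before the last such insertion, the excess of $J\times(0,s]$ was negative. So $e(J,s)<1$ in either case. Since $J\times(s,t]$ contains no inserted points, \eqref{onesided} follows.

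For a grid value $x$, there is a partition of $(0,1]$ into at most $\ell+1$ dyadic intervals, of length at least $2^{-\ell}$, each contained in $(0,x]$ or in $(x,1]$. Let $S(x,t)$ be the sum of $W(J,t)$ over this partition. By \eqref{onesided}, both $e((0,x],t)$ and $e((x,1],t)$ are at most $\ell+1+S(x,t)$. The algorithm makes their sum nonnegative. Hence
\begin{equation}\label{gridbound}
|e((0,x],t)|\le\ell+1+S(x,t).
\end{equation}

\emph{Step 2. The size of $S(x,t)$.} Replace, for a moment, the $n-r$ retained points by a Poisson process of intensity $(n-r)\mu$. If $\Pi$ counts its points in a set of measure $a$, then
\[
\E\exp\bigl((\Pi-na)/T\bigr)=\exp\bigl(a\,((n-r)e^{r/n}-n)\bigr)\le1.
\]
Let $s$ decrease from $t$ and apply the maximal inequality for nonnegative supermartingales. This gives $\PP\{W(J,t)>w\}\le e^{-w/T}$, and so $\E\exp(W(J,t)/2T)\le2$. The intervals of the partition are disjoint, so the variables $W(J,t)$ are independent. In the Poisson model we therefore have $\E\exp(S(x,t)/2T)\le2^{\ell+1}$.

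Adding points can only increase $S(x,t)$, and the Poisson process has at least $n-r$ points with probability at least $1/2$. For the actual sample, it follows that
\begin{equation}\label{mgfS}
\E\exp\bigl(S(x,t)/2T\bigr)\le2^{\ell+2}.
\end{equation}

\emph{Step 3. General orthants.} Let $\xi=\sum_{i\le n-r}\delta_{X_i}-(n-r)\mu$. Then $e\ge\xi-r\mu$ as measures. Let $\Theta$ be the maximum of $\|\xi|_U\|$ over the $2^{\ell+1}$ rows and columns $U$ of the grid. Given an orthant $B$ with corner in the unit square, round the corner down and up to get grid orthants $B^-\subset B\subset B^+$. Each of the sets $B\setminus B^-$ and $B^+\setminus B$ has $\mu$-measure at most $2^{1-\ell}$. Each has $\xi$-measure at least $-4\Theta$, since moving one coordinate of the corner inside a row or column changes $\xi(B)$ by at most $2\Theta$. By \eqref{scales},
\begin{equation}\label{sandwich}
e(B^-)-4\Theta-2T\le e(B)\le e(B^+)+4\Theta+2T.
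\end{equation}

Fix a row or column $U$ and let $N$ be the number of retained points in it. Given $N$, these points are iid with law $\mu(\cdot\mid U)$. Let $D_N$ be their discrepancy with respect to this law. Then $\|\xi|_U\|\le|N-\E N|+ND_N$. The VC bound and the bounded differences inequality give
\[
\E\bigl[\exp(2ND_N/T)\mid N\bigr]\le\exp\bigl(C\sqrt N/T+N/2T^2\bigr)\le C\exp(N/T^2).
\]
The variable $N$ is binomial with mean at most $T^2$ by \eqref{scales}, and $T\ge1$. So $\E\exp(N/T^2)\le C$ and $\E\exp(2|N-\E N|/T)\le C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mgfU}
\E\exp\bigl(\|\xi|_U\|/T\bigr)\le C.
\end{equation}

Apply Markov's inequality to \eqref{mgfS} and \eqref{mgfU}, and take a union bound over all grid points, rows and columns. With probability at least $1-e^{-u}$, both $\max_{x,t}S(x,t)$ and $\Theta$ are at most $CT(\ell+u)$. Now \eqref{gridbound} and \eqref{sandwich} give the required bound on $\|e\|$.
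\end{proof}

If $m<2$, then \eqref{eq:main} is trivial. Otherwise take $r=\lfloor m/2\rfloor\ge m/4$ and $u=1$. Since $\ell\le CL$, at most $m/2$ moves give $D_n\le CL/m$ with probability at least $1/2$. Lemma~\ref{half} completes the proof of Theorem~\ref{main}.

\section{Complexity of Algorithm 1}\label{complexity}

For a measure with uniform marginals, Algorithm~1 takes $O(n\ell)$ operations, counting an evaluation of the distribution function as one operation. For $r=\lfloor m/2\rfloor$, this is $O(n\ln(em^2/n))$.

To see this, bucket the retained points into the $2^\ell\le2n$ rows, and keep a counter of the points below the sweep line for each dyadic interval. Each retained or inserted point updates $\ell+1$ counters, and each insertion evaluates $O(\ell)$ excesses. There are at most $n$ insertions, because an insertion happens only when fewer than $n$ points lie below the sweep line.

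\section{Proof of Proposition \ref{lower}}\label{sec:lower}

In each dimension, we bound the discrepancy from below by a statistic $H$ that is large on average and insensitive to single moves. Suppose that moving one point changes $H$ by at most $b$. By McDiarmid's inequality, with probability at least $1-e^{-2k}$,
\begin{equation}\label{robust}
H(\tilde X)\ge\E H(X)-2bm\quad\text{for every $\tilde X$ within $m$ moves of $X$.}
\end{equation}
To estimate $\E H$, we use the following fact. If $S$ is a sum of independent centered variables bounded by $1$, and $\sigma^2=\Var S$, then $\E S^4\le3\sigma^4+\sigma^2$. So H\"older's inequality gives
\begin{equation}\label{firstmoment}
\E|S|\ge\sigma^2/\sqrt{3\sigma^2+1}.
\end{equation}
Below, $\Lambda\ge2$ is a sufficiently large constant.

\subsection{The plane}
Let $\mu$ be uniform on $[0,1]^2$. We may assume that all points lie in the square, since projecting them onto it does not increase the discrepancy. Schmidt's theorem \cite{Sch} states that any $n$ points satisfy $nD_n\ge c\ln(en)$. This settles the case $2\Lambda k>n$, where $m\ge cn$. So assume $2\Lambda k\le n$, and let $\ell$ be the least integer with $2^\ell\ge\Lambda k$. Then $2^\ell\le n$.

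We use the Riesz product of Hal\'asz \cite{Hal}. For a dyadic interval $I$, let $h_I$ equal $-1$ on its left half and $1$ on its right half, and let $\phi_I$ be the tent function of height $1$ on $I$. Both vanish outside $I$. For dyadic rectangles $R$, define $h_R$ and $\phi_R$ as tensor products. Given any points $z_1,\dots,z_n$, put
\[
D(x)=\#\{i:\ z_i\le x\}-nx_1x_2,\qquad c_R=\sum_{i=1}^n\phi_R(z_i)-n\int\phi_R.
\]
Integration gives $\int Dh_R=|R|c_R/4$. Let $\Gamma_{a,b}$ be the sum of $|c_R|$ over the dyadic rectangles of size $2^{-a}\times2^{-b}$.

For $0\le a\le\ell$, let $f_a=\sum\operatorname{sign}(c_R)h_R$, summed over the rectangles of size $2^{-a}\times2^{a-\ell}$, with $\operatorname{sign}(0)=1$. For a small constant $\gamma\in(0,1/4]$, let
\[
\Psi=\prod_{a=0}^\ell(1+\gamma f_a)-1.
\]
A product of distinct functions $f_j$, with least index $a$ and greatest index $b$, equals $\pm h_R$ on each dyadic rectangle $R$ of size $2^{-b}\times2^{a-\ell}$. In particular it has mean zero. Since $\Psi+1\ge0$, we get $\|\Psi\|_1\le2$. Expanding the product, we obtain
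\begin{equation}\label{riesz}
nD_n\ge\frac12\int D\Psi\ge\frac{\gamma\,2^{-\ell}}8\,H,
\end{equation}
where
\[
H=\sum_{a=0}^\ell\Gamma_{a,\ell-a}-\gamma\sum_{0\le a<b\le\ell}\frac{(1+\gamma)^{b-a-1}}{2^{b-a}}\,\Gamma_{b,\ell-a}.
\]
One move changes each $\Gamma_{a,b}$ by at most $2$, and so changes $H$ by at most $2(\ell+1)/(1-\gamma)\le3(\ell+1)$.

For the iid sample, $c_R$ is centered, with variance between $cn|R|$ and $n|R|$. Hence $\E\Gamma_{a,b}\le\sqrt{n2^{a+b}}$ for all $a,b$, and $\E\Gamma_{a,\ell-a}\ge c_0\sqrt{n2^\ell}$ by \eqref{firstmoment}, with an absolute constant $c_0>0$. Therefore
\[
\E H\ge(\ell+1)\sqrt{n2^\ell}\,\Bigl(c_0-\gamma\sum_{j\ge1}(1+\gamma)^{j-1}2^{-j/2}\Bigr)\ge7(\ell+1)m,
\]
if we first choose $\gamma$ small and then $\Lambda$ large. On the event \eqref{robust}, we have $H(\tilde X)\ge(\ell+1)m$. Then \eqref{riesz} gives $nD_n\ge cLm/k=cLn/m$, as required.

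\subsection{A set on which no weights are balanced}
For higher dimensions, we need a version of the lower bound in \cite{Wei,Wen,Lei} that holds for arbitrary real weights in place of signs. Write $[p]=\{1,\dots,p\}$.

\begin{lemma}\label{sidon}
Let $d\ge2$ and $p\ge1$. There is a set $P\subset[p]^d$, mapped bijectively onto $[p]$ by each coordinate, such that every signed measure $a$ on $P$ satisfies
\[
\|a\|\ge c\ln^{d-1/2}(ep)\cdot\frac1p\sum_{z\in P}|a(z)|.
\]
\end{lemma}

We derive this from a Gaussian small ball estimate. Estimates of this type were recently proved by Bilyk, Neumayer and T.~Ullrich \cite{BNU}; see also \cite{Lei}. We claim no novelty for Lemma~\ref{smallball}, and prove it to keep the paper self-contained. The idea of accumulating the conditional gains of a potential over the scales of one coordinate is due to Wei \cite{Wei}.

Let $\psi$ vanish outside $[0,1]$, take the values $0,1,-1,-1,1,0$ at the points $0,\frac15,\dots,1$, and be affine in between. It is symmetric about $1/2$ and has mean zero, so it is orthogonal to affine functions. For a closed $5$-adic interval $I\subset[0,1]$, let $\psi_I$ be the copy of $\psi$ transported affinely to $I$. If $J\subsetneq I$, then $\psi_I$ is affine on $J$. It follows that both $\{\psi_I\}$ and $\{\psi_I'\}$ are orthogonal systems in $L^2[0,1]$.

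For a $5$-adic box $R$, let $\psi_R$ be the tensor product. Given $\ell\ge1$, let $\cR$ be the family of $5$-adic boxes in $[0,1]^d$ of volume $5^{-\ell}$. Its size is $N=\binom{\ell+d-1}{d-1}5^\ell$.

\begin{lemma}\label{smallball}
If $d\ge2$ and $g_R$ are independent standard normal variables, then
\[
\PP\Bigl\{\Bigl\|\sum_{R\in\cR}g_R\psi_R\Bigr\|_\infty\le c\,\ell^{d/2}\Bigr\}\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
Write points of the cube as $(x,y)$ with $x\in[0,1]$. The sum equals $\sum_I\psi_I(x)A_I(y)$, where $I$ runs over the intervals of length $5^{-j}$, $0\le j\le\ell$, and
\[
A_I=\sum_{R':\ I\times R'\in\cR}g_{I\times R'}\,\psi_{R'}.
\]
Let $J_1,\dots,J_5$ be the children of $I$, from left to right. Define
\[
M_I(y)=\max_{x\in I}\sum_{J\subseteq I}\psi_J(x)A_J(y),\qquad
G_I=\int\Bigl(M_I-\frac15\sum_{i=1}^5M_{J_i}\Bigr)dy,
\]
with $M_J=0$ when $|J|=5^{-\ell-1}$. By telescoping,
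\begin{equation}\label{telescope}
\sum_I|I|\,G_I=\int M_{[0,1]}\,dy\le\Bigl\|\sum_Rg_R\psi_R\Bigr\|_\infty.
\end{equation}
Reveal the functions $A_I$ one at a time, shorter intervals first. Fix $I$ of length $5^{-j}$ and condition on everything revealed before $A_I$.

We first bound the conditional mean of $G_I$. Fix $y$, and let $x_i\in J_i$ attain the maximum in $M_{J_i}(y)$. These points do not depend on $A_I$. Put $u_i=M_{J_i}(y)+\psi_I(x_i)A_I(y)$. Then
\[
M_I(y)\ge\max_iu_i\ge\frac15\sum_{i=1}^5u_i+\frac15|u_1-u_3|.
\]
Here $\psi_I(x_1)\ge0$ and $\psi_I(x_3)=-1$. Since $A_I(y)$ is symmetric, $\E u_i=M_{J_i}(y)$ and $\E|u_1-u_3|\ge\E|A_I(y)|$. Thus $\E G_I\ge c\int\sigma(y)\,dy$, where $\sigma^2(y)=\sum_{R'}\psi_{R'}(y)^2$. The boxes $R'$ come in $s_j=\binom{\ell-j+d-2}{d-2}$ shapes, and those of each shape tile $[0,1]^{d-1}$. So $\sigma^2\le s_j$ and $\int\sigma^2\ge cs_j$, which gives $\E G_I\ge c\sqrt{s_j}$. Consequently, the conditional means of the terms $|I|G_I$ add up to at least
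\[
c\sum_{j=0}^\ell\sqrt{s_j}\ge c_1\ell^{d/2}.
\]

Next we bound the fluctuations. Replacing $A_I$ by $\tilde A_I$ changes $G_I$ by at most $\|A_I-\tilde A_I\|_1\le\|A_I-\tilde A_I\|_2$. The functions $\psi_{R'}$ are orthogonal, with squared norms at most $5^{j-\ell}$. Hence $|I|G_I$ is a Lipschitz function of the coefficients of $A_I$, with squared Lipschitz constant at most $5^{-\ell-j}$. By Gaussian concentration, it is conditionally subgaussian with this variance proxy. The proxies add up to $(\ell+1)5^{-\ell}$, so the Azuma argument yields
\[
\PP\Bigl\{\sum_I|I|G_I\le\frac{c_1}2\ell^{d/2}\Bigr\}\le\exp\Bigl(-\frac{c_1^2\,\ell^d\,5^\ell}{8(\ell+1)}\Bigr)\le e^{-cN}.
\]
Combine this with \eqref{telescope}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sidon}]
Let $F$ be the convex hull of the functions $\pm\one_B$, where $B$ is an orthant. We show that $F$ has large entropy, passing from small balls to distribution functions by duality as in Blei, Gao and Li \cite{BGL}. Then we extract $P$ using \eqref{RV2}.

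\emph{Step 1. Entropy.} Let $K=\{a\in\R^{\cR}:\ \|\sum a_R\psi_R\|_\infty\le1\}$, and let $B_2$ be the Euclidean unit ball. Write $\cN(U,U')$ for the least number of translates of $U'$ that cover $U$. By Lemma~\ref{smallball} and Anderson's inequality, every translate of $c\ell^{d/2}K$ has Gaussian measure at most $e^{-cN}$. The ball $2\sqrt NB_2$ has Gaussian measure at least $1/2$. Hence
\[
\cN(B_2,\rho K)\ge\tfrac12e^{cN}\quad\text{for }\rho=c\,\ell^{d/2}/\sqrt N.
\]
The duality theorem of Artstein, Milman and Szarek \cite{AMS} states that
\[
\ln\cN(B_2,\rho K)\le C\ln\cN(K^\circ,c\rho B_2)
\]
for every symmetric convex body $K$ and every $\rho>0$, with absolute constants. So for $\ell\ge\ell_0(d)$, the polar body $K^\circ$ contains at least $e^{cN}$ points at mutual distances at least $c\rho$.

The body $K^\circ$ is the convex hull of the vectors $\pm(\psi_R(x))_{R\in\cR}$, $x\in[0,1]^d$. Consider the linear map
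\[
f\mapsto\Bigl(\int_{[0,1]^d}f\;\partial_1\cdots\partial_d\psi_R\Bigr)_{R\in\cR}.
\]
It sends the indicator of the orthant with corner $x$ to $(\psi_R(x))_R$, so every point of $K^\circ$ has a preimage in $F$. The functions $\partial_1\cdots\partial_d\psi_R$ are orthogonal, with squared norms $C5^\ell$. So the map has norm at most $C5^{\ell/2}$ on $L^2[0,1]^d$. Thus $F$ contains at least $e^{cN}$ functions whose mutual $L^2$ distances are at least
\[
c\rho\,5^{-\ell/2}\ge t:=c\,\ell^{d-1/2}/N.
\]
These functions are constant on the cells of a finite partition, so Lebesgue measure can be replaced by a finitely supported one. Therefore $\Ent(F,t)\ge cN$.

\emph{Step 2. Shattering.} A finite set $P$ is $s$-shattered by $F$ if and only if
\begin{equation}\label{shatter}
\|a\|\ge\frac s2\sum_{z\in P}|a(z)|\quad\text{for all signed measures $a$ on $P$.}
\end{equation}
Indeed, if $P$ is shattered, take $f,f'\in F$ realizing the sign pattern of $a$ and its opposite. Then $s\sum|a(z)|\le a(f-f')\le2\|a\|$. Conversely, \eqref{shatter} and the separation theorem show that the restriction of $F$ to $P$ contains the cube $[-s/2,s/2]^P$.

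Let us verify the hypothesis of \eqref{RV2}. Let $P$ be $s$-shattered, and let $P'=P+(w,-w,0,\dots,0)$ with $w$ large. Every subset of $P$ cut out by an orthant is also cut out by an orthant that misses $P'$, and vice versa. So $\|a+a'\|\ge\max\{\|a\|,\|a'\|\}$ for $a$ on $P$ and $a'$ on $P'$. By \eqref{shatter}, $P\cup P'$ is $(s/2)$-shattered. Hence $v(F,s/2)\ge2v(F,s)$.

Now \eqref{RV2} and Step~1 give a $ct$-shattered set with at least $c_2N$ points. Given $p$, take the least $\ell\ge\ell_0$ with $c_2N\ge p$. Then $N\le Cp$ and $\ell\ge c\ln(ep)$. By \eqref{shatter}, any $p$ points of the shattered set satisfy the desired inequality. Finally, replace each coordinate by its rank, breaking ties arbitrarily. Every subset that was cut out by an orthant still is, so the inequality is preserved.
\end{proof}

\subsection{Dimensions other than two}
Lemma~\ref{sidon} says nothing about points placed outside $P$. To control them, we repeat $P$ periodically. The empty space is then covered by flats of codimension two, and for $d\ge3$ each flat serves many copies of $P$ at once.

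Let $P$ be as in Lemma~\ref{sidon}, and let $q\ge p^2$ be an integer. Define
\[
Z=P+p\,\{0,\dots,q-1\}^d\subset[pq]^d,\qquad M=|Z|=pq^d.
\]
To each $z\in[pq]^d$, attach the cell $Q_z=z+(-1,0]^d$.

\begin{lemma}\label{periodic}
Let $d\ge3$. If a signed measure $\nu$ on $\R^d$ satisfies $\nu(Q_z)\ge0$ for all $z\in[pq]^d\setminus Z$, then
\[
\|\nu\|\ge c\ln^{d-1/2}(ep)\cdot\frac1M\sum_{z\in Z}|\nu(Q_z)|.
\]
\end{lemma}

\begin{proof}
Regard $a(z)=\nu(Q_z)$ as a signed measure on $[pq]^d$. By inclusion--exclusion, $|a(U)|\le2^d\|\nu\|$ for every axis-parallel box $U$.

Let $z\in[pq]^d\setminus Z$. There is exactly one $z^*\in P$ with $z^*_1\equiv z_1\pmod p$. Since $z\notin Z$, we have $z^*_i\not\equiv z_i\pmod p$ for some $i\ge2$. Then the flat $\{w\in[pq]^d:\ w_1=z_1,\ w_i=z_i\}$ contains $z$ and misses $Z$. So the complement of $Z$ is a union of at most $d(pq)^2$ boxes, on which $a$ is nonnegative. Since $p^2q^2\le q^3\le q^d$,
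\begin{equation}\label{stray}
a([pq]^d\setminus Z)\le d\,2^dq^d\,\|\nu\|.
\end{equation}

Split $[pq]^d$ into $q^d$ translates $U$ of $[p]^d$. Each $U\cap Z$ is a translate of $P$, so Lemma~\ref{sidon} gives
\[
c\ln^{d-1/2}(ep)\cdot\frac1p\sum_{z\in U\cap Z}|a(z)|\le\bigl\|a|_{U\cap Z}\bigr\|\le2^d\|\nu\|+a(U\setminus Z).
\]
Average over $U$ and use \eqref{stray}.
\end{proof}

Let $d\ge3$. Given a number $M_0\ge2$, take $p=\lfloor M_0^{1/(2d+1)}\rfloor$ and $q=\lceil(M_0/p)^{1/d}\rceil$. Then $q\ge p^2$ and $M_0\le M\le2^dM_0$. Let $\mu$ be uniform on $Z$. For any points $x_1,\dots,x_n\in\R^d$, put
\[
H=\sum_{z\in Z}\Bigl|\#\{i:\ x_i\in Q_z\}-\frac nM\Bigr|.
\]
Lemma~\ref{periodic}, applied to $\nu=\sum\delta_{x_i}-n\mu$, gives
\begin{equation}\label{DH}
nD_n\ge c\ln^{\alpha_d}(eM_0)\,\frac HM.
\end{equation}
For $d=1$, take $M=\lceil M_0\rceil$ and $Z=[M]$. Then \eqref{DH} holds as well, since each term of $H$ is at most $2nD_n$.

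If $2^d\Lambda k\le n$, choose $M_0=\Lambda k$, so that $2\le M\le n$. By \eqref{firstmoment},
\[
\E H\ge c\sqrt{nM}\ge c\sqrt\Lambda\,m\ge5m.
\]
One move changes $H$ by at most $2$. On the event \eqref{robust} we thus have $H(\tilde X)\ge m$, and \eqref{DH} yields $nD_n\ge cL^{\alpha_d}m/k=cL^{\alpha_d}n/m$.

If $2^d\Lambda k>n$, then $m\ge cn$, and we choose $M_0=2n$. Since $n/M\le1/2$, every term of $H$ is at least $n/M$, wherever the points lie. So $H\ge n$, and \eqref{DH} yields $nD_n\ge c\ln^{\alpha_d}(en)\ge cL^{\alpha_d}n/m$. Proposition~\ref{lower} is proved.

\section{Proof of Corollary \ref{hard}}

For each $j\ge1$, form the set $Z$ with $p=2^j$ and $q=4^j$. Scale the cube $(0,pq]^d$ by the factor $16^{-j}$ and translate it onto $(2^{-j},2^{1-j}]^d$. Let $E_j$ be the image of $\bigcup_{z\in Z}Q_z$. The target cubes are disjoint. Let $\mu$ be the uniform distribution on $E=\bigcup_jE_j$. Each cell of $E_j$ has measure $w_j=16^{-jd}/|E|$.

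Given $n$, let $j\ge1$ be the least index with $nw_j\le1/2$. Since $|E|\le1$, we have $nw_j\ge16^{-d}/2$ and $16^{jd}\ge2n$. For any points $x_1,\dots,x_n$, the measure $\nu=\sum\delta_{x_i}-n\mu$ satisfies $|\nu(Q)|\ge nw_j$ on every cell $Q$ of $E_j$, because counts are integers. It is nonnegative on the other cells of the $j$-th cube. Lemma~\ref{periodic}, after rescaling, gives
\[
nD_n=\|\nu\|\ge c\,j^{d-1/2}\,nw_j\ge c\ln^{d-1/2}(en).
\]

\end{document}
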